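\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb CP}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\ve}{\varepsilon}

\title{Four-dimensional shrinking Ricci solitons with large isometry group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the complete gradient shrinking Ricci solitons of dimension four whose isometry group has dimension at least four. Each of them is locally symmetric, Einstein or K\"ahler. No curvature or asymptotic condition is imposed. We then show that the same list contains all non-compact four-dimensional shrinking solitons of cohomogeneity one under a compact group.
\end{abstract}

\maketitle

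\section*{Introduction}

The aim of this article is to determine all complete four-dimensional gradient shrinking Ricci solitons whose isometry group has dimension at least four.

The corresponding question for compact Einstein manifolds was answered by L.~B\'erard-Bergery and A.~Derdzi\'nski, see \cite{BB} and \cite[Ch.~9]{Besse}. Together with the known constructions of solitons, their result gives the following simply connected examples:
\begin{enumerate}
\item[(i)] the products $\R^4$, $S^2\times\R^2$ and $S^3\times\R$;
\smallskip
\item[(ii)] the Einstein spaces $S^4$, $\CP^2$, $S^2\times S^2$, and the Page metric on $\CP^2\#\overline{\CP}{}^2$ \cite{Page};
\smallskip
\item[(iii)] two ${\rm U}(2)$-invariant K\"ahler solitons: that of Koiso and Cao on $\CP^2\#\overline{\CP}{}^2$ \cite{Koiso,Cao}, and that of Feldman, Ilmanen and Knopf on the blow-up of $\mathbb C^2$ at the origin \cite{FIK}.
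\end{enumerate}
We prove that {\it there are no others} (Theorem~\ref{th1}).

Shrinking solitons are the models for Type I singularities of the Ricci flow. In real dimension four the K\"ahler ones are classified \cite{BCCD,LW}, and J.~Xie has recently shown that the almost K\"ahler ones are K\"ahler \cite{Xie}. Without such a hypothesis, the problem has been difficult even when symmetry reduces it to an ODE system, because that system has no known explicit general solution. The ${\rm SO}(4)$-invariant case is due to B.~Kotschwar \cite{Kot}. For ${\rm SO}(2)\times{\rm SO}(3)$-invariant solitons on $S^4$, T.~Buttsworth proved a compactness theorem and conjectured that the round metric is the only one \cite{Bu}. For ${\rm U}(2)$, A.~Appleton excluded solitons on the line bundles ${\mathcal O}(-n)$, $n\ge2$, under additional assumptions on the curvature and on the metric coefficients \cite{App}. Numerical searches for new compact examples were made by Dancer, Hall and Wang \cite{DHW} and by P.~Donovan \cite{Do}. To our knowledge, the uniqueness of the two solitons in (iii) among ${\rm U}(2)$-invariant Riemannian solitons was open.

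We share a Hermitian point of view with the work of V.~Apostolov and P.~Gauduchon on Einstein Hermitian metrics \cite{AG}, which builds on \cite{De}. A metric of cohomogeneity one under a four-dimensional group carries two conformally K\"ahler structures of opposite orientations \cite[Sec.~2.1]{AG}. We express the field equations through the Lee forms, and differentiate once more to obtain a closed system. For a soliton, this yields an identity which gives the derivative of the anti-invariant part of the Ricci tensor in terms of {\it the scalar product of the two Lee forms}. The identity forces that scalar product to change sign unless the metric is Einstein or K\"ahler. The main work is to show that it cannot change sign. The quantities which measure the failure of the two K\"ahler conditions have also been used for the Ricci flow in \cite{IKS,App}.

\smallskip

The material is arranged in three sections.

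\smallskip

Section 1 collects general facts about solitons of cohomogeneity one. We control their growth at infinity, show that the potential is monotone, and derive the system just described (Proposition~\ref{system}).

\smallskip

Section 2 contains the classification. One Lee form is handled by a maximum principle (Section 2.1). The other requires a comparison argument (Section 2.2).

\smallskip

Section 3 treats three-dimensional groups. A soliton of cohomogeneity one has an additional symmetry if it is non-compact or if the group has a fixed point (Theorem~\ref{th2}). We finish with an application to the Ricci flow and an account of the cases which remain open.

\section{Ricci solitons, cohomogeneity one and Hermitian structures in dimension 4}

\subsection{Shrinking solitons and their isometries}

Throughout, a {\it soliton} is a complete connected Riemannian manifold $(M,g)$, with a function $f$ such that
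\begin{equation}\label{soliton}
\Ric+D^gdf=g.
\end{equation}
The metric is real-analytic, and $\Delta f-|df|^2+2f$ is constant, where $\Delta={\rm tr}\,D^gd$. We shall use three further results.
\begin{enumerate}
\item[(A)] The function $f$ is proper and bounded below, and $|df|\le r+C$, where $r$ is the distance to a fixed point \cite{Chen,CZ}. The group $\pi_1(M)$ is finite \cite{Wy}.
\item[(B)] The simply connected solitons of dimension three are $\R^3$, $S^2\times\R$ and $S^3$ \cite{CCZ}. Hence those of dimension two are $\R^2$ and $S^2$.
\item[(C)] A compact simply connected Einstein 4-manifold whose isometry group has dimension at least four is one of the spaces (ii) \cite{BB}, \cite[Ch.~9]{Besse}.
\end{enumerate}

By (B), a simply connected four-dimensional soliton which splits off a line is one of the spaces (i). In the rest of this section, $M$ has dimension four, is simply connected, and does not split off a line.

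If $\gamma$ is an isometry, then $f\circ\gamma-f$ has parallel gradient, so it is constant. The constant is zero because $f$ attains its minimum. Thus $f$ is invariant, and by (A) the isometry group is compact.

Suppose that a compact connected group acts isometrically with three-dimensional principal orbits. Since $M$ is simply connected, the orbit space is an interval, with interior $(t_-,t_+)$ say, and each finite endpoint corresponds to an orbit of codimension at least two. We call $t_-$ and $t_+$ the {\it left end} and the {\it right end}.

\subsection{Diagonal metrics}

We shall meet two families of metrics. The {\it biaxial} ones are
\begin{equation}\label{biaxial}
g=dt^2+a^2\sigma^2+b^2g_0,\qquad d\sigma=2\ve\,\omega_0,\qquad \ve\in\{0,1\},
\end{equation}
where $g_0$ is the metric of curvature $4$ on $S^2$ and $\omega_0$ is its area form. We put $(a_1,a_2,a_3)=(a,b,b)$. The Ricci tensor of an orbit has eigenvalues
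$$R_1=\frac{2\ve a^2}{b^4},\qquad R_2=R_3=\frac4{b^2}-\frac{2\ve a^2}{b^4}.$$
The second family consists of the ${\rm SU}(2)$-invariant metrics
\begin{equation}\label{triaxial}
g=dt^2+\sum_i a_i^2\sigma_i^2,\qquad R_i=2\,\frac{a_i^4-(a_j^2-a_k^2)^2}{(a_1a_2a_3)^2},
\end{equation}
where $d\sigma_i=2\sigma_j\wedge\sigma_k$ for $(i,j,k)$ cyclic.

A prime denotes $d/dt$. For both families, put
$$u=f',\qquad L_i=\frac{a_i'}{a_i},\qquad \mu=e^{-f}a_1a_2a_3,\qquad \xi=\frac{\mu'}{\mu}=\sum_iL_i-u.$$
The tangential and normal components of (\ref{soliton}) are, cf.\ \cite{DHW},
\begin{equation}\label{ode}
(\mu L_i)'=\mu(R_i-1),\qquad \xi'=-1-|L|^2 .
\end{equation}
Differentiating the constant function $u'+\xi u+2f$ gives
\begin{equation}\label{ueq}
u''+\xi u'+(1-|L|^2)\,u=0 .
\end{equation}

The first lemma disposes of all boundary terms at an infinite end.

\begin{Lemma}\label{growth}
If $t_+=\infty$, then $\xi=-t+O(1)$, and the functions $a_i^{\pm1}$, $L_i$, $L_i'$, $u$, $u'$ are $O(e^{C\sqrt t})$ for some $C$. Consequently, the product of $e^{-f}$ with any polynomial in these functions tends to zero. The same holds at the left end if $t_-=-\infty$.
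\end{Lemma}

\begin{proof}
Let $I(t)=\int_{t_0}^t|L|^2$. By (\ref{ode}) and (A), there is a constant $C>0$ with
$$I={\rm const}-t+u-\sum_iL_i\le C+\sqrt{3I'}.$$
If $I$ ever exceeded $2C$, we would have $I'\ge I^2/12$ from then on, and $I$ would blow up in finite time. So $I$ is bounded. It follows that $\xi=-t+O(1)$ and, by the Cauchy--Schwarz inequality, $\log a_i=O(\sqrt t)$. In particular, $\mu$ and $e^{-f}$ are of the form $e^{-t^2/2+O(t)}$, and $R_i=O(e^{C\sqrt t})$.

By (\ref{ode}), $\mu L_i$ has a limit, which is zero because $L_i$ is square integrable. Thus $\mu L_i=-\int_t^\infty\mu(R_i-1)$. Since $\mu(t+s)\le\mu(t)e^{-s}$ for large $t$ and $s\ge0$, we get $L_i=O(e^{C\sqrt t})$. The bounds for $L_i'$ and for $u'=\sum_iL_i'-\xi'$ follow from (\ref{ode}).
\end{proof}

The next lemma is a one-dimensional form of the Bakry--\'Emery eigenvalue estimate.

\begin{Lemma}\label{monotone}
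If $f$ is not constant, then $u$ has no zero in $(t_-,t_+)$.
\end{Lemma}

\begin{proof}
Suppose that $u(t_0)=0$. Reversing $t$ if necessary, we may assume $\xi(t_0)\le0$. Then $\xi+t-t_0\le0$ for $t\ge t_0$, by (\ref{ode}). Let $t_1$ be the next zero of $u$, or $t_+$ if there is none, and let $v=|u|$ on $(t_0,t_1)$. By (\ref{ueq}),
$$\big(\mu((t-t_0)v'-v)\big)'=\mu v\,\big((t-t_0)|L|^2-(\xi+t-t_0)\big)\ge0 .$$
The function being differentiated vanishes at $t_0$. Its limit at $t_1$ is non-positive: this is clear at a zero of $u$, it holds at a singular orbit because $\mu$ vanishes there, and at infinity it follows from Lemma~\ref{growth}. Hence $L=0$ on $(t_0,t_1)$, and $\partial_t$ is parallel there. By analyticity $M$ splits off a line, contrary to our assumption.
\end{proof}

\subsection{The two Hermitian structures of a biaxial metric}

For the metric (\ref{biaxial}), introduce the variable $y$ by $dy=a\,b^{-2}dt$. A dot denotes $d/dy$, and $(y_-,y_+)$ is the range of $y$. We put
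$$B=b^2,\qquad \rho=\frac{a^2}{b^2},\qquad Q=\frac{\dot b}b=\frac{bb'}a,\qquad P=\dot f=\frac{b^2u}a,$$
$$S=Q-\tfrac12P,\qquad E=e^{-f}B,\qquad H=\dot P-2QP .$$
Thus $\dot B=2QB$ and $\dot E=2SE$.

The 2-forms $F_\pm=a\,dt\wedge\sigma\pm b^2\omega_0$ are the K\"ahler forms of two Hermitian structures $J_\pm$ of opposite orientations. They satisfy $dF_\pm=-2\theta_\pm\wedge F_\pm$, with Lee forms
$$\theta_\pm=(\pm\ve-Q)\,dy,\qquad\text{so that}\qquad (\theta_+,\theta_-)=\frac\rho B\,(Q^2-\ve).$$
In particular $J_\pm$ is K\"ahler exactly when $Q\equiv\pm\ve$. The function $H$ measures the $J_\pm$-anti-invariant part of the Ricci tensor. Indeed, with $e=J_\pm\partial_t$, equation (\ref{soliton}) gives
\begin{equation}\label{anti}
\Ric(e,e)-\Ric(\partial_t,\partial_t)=u'-\frac{a'}a\,u=\frac\rho B\,H .
\end{equation}

\begin{prop}\label{system}
A biaxial soliton satisfies
\begin{align}
(E\rho\,Q)^{\cdot}&=E\,(4-2\ve\rho-B),\label{eB}\\
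(E\dot\rho)^{\cdot}&=8E\,(\ve\rho-1),\label{erho}\\
\dot Q&=Q^2-\ve+\tfrac12H,\label{eQ}\\
(E\rho^2H)^{\cdot}&=2E\rho^2P\,(Q^2-\ve).\label{eH}
\end{align}
Moreover, $E\rho^2H$ tends to zero at both ends.
\end{prop}

\begin{proof}
For any function $\phi$ of $t$ we have $\mu\phi'=E\rho\,\dot\phi$ and
$$\mu^{-1}(\mu\phi')'=(EB)^{-1}(E\rho\,\dot\phi)^{\cdot}.$$
Taking $\phi=\log b$ and $\phi=\log(a/b)$ in (\ref{ode}) gives (\ref{eB}) and (\ref{erho}).

Computed from the metric, the left-hand side of (\ref{anti}) is
$$R_1+\frac{2a}b\Big(\frac{b'}a\Big)'=\frac{2\rho}B\,(\ve+\dot Q-Q^2).$$
This proves (\ref{eQ}).

By (\ref{ode}), $a''+\xi a'=(L_1^2+R_1-1)\,a$. Combining this with (\ref{ueq}), we obtain
$$\big(\mu(au'-a'u)\big)'=\mu\,a\,u\,(2L_2^2-R_1).$$
Here $\mu(au'-a'u)=E\rho^2H$, $\mu u=E\rho P$ and $2L_2^2-R_1=2\rho(Q^2-\ve)/B$, whence (\ref{eH}). Finally, $\mu(au'-a'u)$ vanishes at a singular orbit, and it tends to zero at an infinite end by Lemma~\ref{growth}.
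\end{proof}

\section{Solitons with an isometry group of dimension at least four}

This section is devoted to the proof of the following result.

\begin{theo}\label{th1}
Let $(M,g,f)$ be a complete four-dimensional gradient shrinking Ricci soliton whose isometry group has dimension at least four. Then its universal cover is homothetic to one of
$$\R^4,\quad S^2\times\R^2,\quad S^3\times\R,\quad S^4,\quad \CP^2,\quad S^2\times S^2,$$
or to the Page metric, the Koiso--Cao soliton or the Feldman--Ilmanen--Knopf soliton.
\end{theo}

Killing fields lift to the universal cover. By (B) and (C), we may therefore adopt the following

\medskip\noindent
{\bf Convention.} In this section, $M$ is simply connected and does not split off a line, $f$ is not constant, and the identity component $G$ of the isometry group has dimension at least four.
\medskip

The compact group $G$ acts effectively on each principal orbit, so these orbits have dimension at least three. Their dimension is exactly three, since $G$ preserves $f$. The principal isotropy group embeds in ${\rm O}(3)$ and has dimension one or three. In the first case the Lie algebra of $G$ is $\mathfrak u(2)$. In the second it is $\mathfrak{so}(4)$, and we replace it by a subalgebra $\mathfrak u(2)$, which has the same orbits. The isotropy circle fixes the central Killing field and rotates the orthogonal plane in the orbit. Hence $g$ is biaxial.

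By Lemma~\ref{monotone}, we can orient $t$ so that
$$P>0\quad\text{on }(y_-,y_+).$$
The left end is then a singular orbit, because $f$ attains its minimum.

\subsection{The first Lee form}

\begin{Lemma}\label{eps}
We have $\ve=1$.
\end{Lemma}

\begin{proof}
If $\ve=0$, then $E\rho^2H$ is non-decreasing by (\ref{eH}), and it vanishes at both ends. So $Q\equiv0$ and $b$ is constant. Then $M$ is the product of a round 2-sphere and a two-dimensional soliton. By (B), it is $S^2\times\R^2$ or $S^2\times S^2$, and the Convention excludes both.
\end{proof}

The principal orbits are thus quotients of ${\rm SU}(2)=S^3$. Their Hopf circles have length $2\pi a/n$, for an integer $n\ge1$ which does not depend on $t$. There are two kinds of singular orbit. At a {\it bolt}, which is a surface, $a=0$, $|a'|=n$ and $b>0$. At a {\it nut}, which is a fixed point, $a=b=0$ and $|a'|=|b'|=1$; in this case $n=1$.

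The functions $a^2$ and $a^2+2b^2$ are sums of squared norms of Killing fields. Like $f$, they are smooth invariant functions on $M$, hence even functions of the distance to a singular orbit. It follows that $\rho$, $P$ and $Q$ are smooth even functions of that distance. Using $\dot\rho=2a'-2\rho Q$, we obtain the following boundary behaviour, where the upper signs refer to the left end.
\begin{itemize}
\item At a bolt, $y$ is finite, $\rho=0$, $\dot\rho=\pm2n$, $E>0$, and $P$, $Q$, $\dot Q$ are finite.
\item At a nut, $y\to\mp\infty$, $\rho\to1$, $Q\to\pm1$, and $E$, $P$, $\dot\rho$, $\dot Q$ tend to zero.
\item At an infinite end, the product of $e^{-f}$ with any polynomial in $B$, $\rho$, $\dot\rho$, $P$, $Q$, $\dot Q$ tends to zero, by Lemma~\ref{growth}.
\end{itemize}
When the left end is a bolt, we normalize $y_-=0$.

\begin{Lemma}\label{upper}
We have $Q\le1$ everywhere.
\end{Lemma}

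\begin{proof}
Let $V=(Q^2-1)/B$. By (\ref{eQ}) and (\ref{eH}),
$$\dot V=QH/B,\qquad (E\rho^2H)^{\cdot}=2EB\rho^2P\,V .$$
Suppose that $Q(y_0)>1$. If $H(y_0)\ge0$, then $E\rho^2H$ and $V$ both increase to the right of $y_0$, as long as $Q>1$. So $Q>1$ up to the right end, and $E\rho^2H$ cannot tend to zero there.

If $H(y_0)<0$, we move to the left. As long as $Q>1$, both $-E\rho^2H$ and $V$ increase in that direction. So $Q>1$ up to the left end, and $E\rho^2H$ cannot tend to zero there. Both cases contradict Proposition~\ref{system}.
\end{proof}

In particular $S<1$ on $(y_-,y_+)$, and $\delta=(1-Q)(1-Q+P)$ is non-negative. Equation (\ref{eQ}) can be rewritten as
\begin{equation}\label{eS}
\dot S=S^2-1-\tfrac14P^2=2S-2+\delta .
\end{equation}
With $w=1-\rho$, equation (\ref{erho}) becomes
\begin{equation}\label{ew}
(E\dot w)^{\cdot}=8Ew,\qquad\text{that is,}\qquad \ddot w+2S\dot w=8w .
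\end{equation}

\begin{Lemma}\label{wpos}
We have $w\ge0$, so that $E\dot w$ is non-decreasing. If the left end is a bolt, then $w>0$ on $[0,y_+)$ and $n=1$.
\end{Lemma}

\begin{proof}
Suppose that $w(y_0)<0$, and move away from $y_0$ in a direction in which $w$ does not increase. By (\ref{ew}), $w$ stays negative and $|E\dot w|$ increases. But $w=1$ at a bolt, and $E\dot w\to0$ at the other kinds of end. Hence $w\ge0$.

If the left end is a bolt, then $w\not\equiv0$. An interior zero of $w$ would be a double zero, so $w>0$. By (\ref{ew}),
$$\big(e^{-4y}E(\dot w+4w)\big)^{\cdot}=-8e^{-4y}Ew\,(1-S)<0 .$$
The function $e^{-4y}E(\dot w+4w)$ has a non-negative limit at the right end. Its value $E(0)(4-2n)$ at $y=0$ is therefore positive, and $n=1$.
\end{proof}

When the left end is a bolt, we shall also use $z=\dot w/w$, which satisfies
\begin{equation}\label{ez}
\dot z=8-z^2-2Sz,\qquad z(0)=-2 .
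\end{equation}

\subsection{The second Lee form}

Put $N=1+Q$, so that $\theta_-=-N\,dy$. We aim at the following statement.

\begin{prop}\label{lower}
The function $N$ is positive on $(y_-,y_+)$.
\end{prop}

Let $\eta=\dot\rho/\rho$. Differentiating (\ref{eQ}) and eliminating $H$ by means of (\ref{eQ}) and (\ref{eH}), we find that ${\mathcal L}N=0$, where
\begin{equation}\label{L}
{\mathcal L}\phi=\ddot\phi+(2\eta-P)\,\dot\phi+2(\eta+Q)(1-Q)\,\phi .
\end{equation}
We say that $y_1\in(y_-,y_+)$ is a {\it first zero} if $N(y_1)=0$ and $N>0$ on $(y_-,y_1)$. Since (\ref{L}) is linear, $\dot N(y_1)<0$ at such a point.

\begin{Lemma}\label{barrier}
If $y_1$ is a first zero, then neither of the following can hold:
\begin{enumerate}
\item[(a)] $\dot\rho\le0$ on $[y_1,y_+)$;
\item[(b)] the right end is not a bolt, and $\rho\ge\frac49$ and $0<\dot\rho<2w$ on $[y_1,y_+)$.
\end{enumerate}
\end{Lemma}

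\begin{proof}
In each case we construct a positive, piecewise smooth $C^1$ function $\phi$ on $[y_1,y_+)$, such that ${\mathcal L}\phi\le0$ wherever $Q\le-1$, and such that
$${\mathcal W}=e^{-f}\rho^2\,(\phi\dot N-N\dot\phi)$$
tends to zero at the right end.

This is enough. Indeed, ${\mathcal W}(y_1)<0$ and $\dot{\mathcal W}=-e^{-f}\rho^2N{\mathcal L}\phi$, so ${\mathcal W}$ does not increase as long as $N<0$. At a next zero of $N$ we would have ${\mathcal W}\ge0$. So there is no such zero, and ${\mathcal W}\le{\mathcal W}(y_1)<0$ up to the right end, a contradiction.

In case (a), take $\phi=1$.

In case (b), take $\phi=(4\rho w)^\alpha$, with $\alpha=1$ where $\rho\le\frac12$ and $\alpha=\frac12$ where $\rho\ge\frac12$. This function is $C^1$. Write
$$Q=-q,\qquad \dot\rho=2w\tau,\qquad \frac w\rho=1+d .$$
Then $0<\tau<1$ and $\eta=2\tau(1+d)$. We have $0\le d\le\frac14$ where $\alpha=1$, and $-1<d\le0$ where $\alpha=\frac12$. In particular $\phi$ and $\dot\phi=2\alpha\tau d\,\phi$ are bounded, so ${\mathcal W}\to0$ at a nut or at an infinite end.

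By (\ref{ew}), $\ddot\rho-P\dot\rho=-8w-2Q\dot\rho$. Therefore $P$ drops out of ${\mathcal L}\phi$, and
$$\frac{{\mathcal L}\phi}\phi=4\alpha\tau^2\big((1+\alpha)d^2-2\big)+4\alpha d\,(q\tau-2)+2\big(2\tau(1+d)-q\big)(1+q).$$
For $q\ge1$, the $q$-derivative of the right-hand side is
$$4\alpha d\tau+4\tau(1+d)-2-4q\le1+5-6=0 .$$
So it suffices to take $q=1$. The expression is convex in $d$, so we need only check the extreme values of $d$:
$$\begin{array}{lll}
\alpha=\frac12,& d=-1:& -\tau^2-2\tau,\\[2pt]
\alpha=\frac12,& d=0:& -4(1-\tau)^2,\\[2pt]
\alpha=1,& d=0:& -8\tau^2+8\tau-4,\\[2pt]
\alpha=1,& d=\frac14:& -\frac{15}2\tau^2+11\tau-6 .
\end{array}$$
The first two are non-positive. The last two are negative, having negative discriminant.
\end{proof}

The delicate case of Proposition~\ref{lower} is that of a bolt at the left end with $S(0)<0$. The Feldman--Ilmanen--Knopf soliton is of this kind. The next two lemmas show that a first zero would then fall under (b).

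\begin{Lemma}\label{negS}
Suppose that the left end is a bolt and $S(0)<0$. Then $S<0$ everywhere, the right end is not a bolt, $N(0)>0$, and on $(0,y_+)$ we have
$$0<\dot\rho<2w,\qquad \log w\le e^{-2y}-1 .$$
\end{Lemma}

\begin{proof}
By (\ref{eS}), $\dot S<0$ at any zero of $S$, so $S$ stays negative. By (\ref{ew}),
$$(\dot w^2-8w^2)^{\cdot}=-4S\dot w^2\ge0,$$
with strict inequality near $y=0$. The function $\dot w^2-8w^2$ takes the same value at every bolt, so the right end is not a bolt. Consequently $E\dot w$ increases to zero, which gives $\dot\rho>0$ and $z<0$.

Next, (\ref{ew}) gives
$$\big(e^{-2y}E(\dot w+2w)\big)^{\cdot}=4e^{-2y}Ew\,(1+S),$$
and the function on the left vanishes at both ends. By (\ref{eS}),
$$(1+S)^{\cdot}=(S-1)(1+S)-\tfrac14P^2 .$$
So once $1+S$ is non-positive, it is negative afterwards. It follows that $1+S$ is positive at $y=0$ and changes sign exactly once. Hence $\dot w+2w>0$ on $(0,y_+)$, that is, $\dot\rho<2w$. Also $N(0)\ge1+S(0)>0$.

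Finally, let $\Gamma=\dot z+2z=8-z^2-2Sz+2z$. From (\ref{eS}) and (\ref{ez}),
$$\dot\Gamma=(2-2z-2S)\,\Gamma+4z^2-2z\delta,$$
and therefore
$$\big(e^{-2y}Ew^2\Gamma\big)^{\cdot}=e^{-2y}Ew^2\,(4z^2-2z\delta)>0 .$$
Since $w^2\Gamma$ is a polynomial in $w$, $\dot w$ and $S$, the function $e^{-2y}Ew^2\Gamma$ tends to zero at the right end. Thus $\Gamma<0$, which means that $e^{2y}z$ decreases. So $z\le-2e^{-2y}$, and integration from $w(0)=1$ gives the last inequality.
\end{proof}

\begin{Lemma}\label{late}
Under the hypotheses of Lemma~\ref{negS}, a first zero satisfies $e^{2y_1}\ge3$.
\end{Lemma}

\begin{proof}
Put $T=4-B+\dot\rho+2\rho(Q+S)$. By (\ref{eB}),
\begin{equation}\label{T1}
(e^{2y}E\rho N)^{\cdot}=e^{2y}E\,T .
\end{equation}
We also have
\begin{gather*}
\ddot\rho+2S\dot\rho=8\rho-8,\qquad (\rho Q)^{\cdot}=4-2\rho-B-2S\rho Q,\\
\dot S=2QS-Q^2-1,
\end{gather*}
by (\ref{erho}), (\ref{eB}) and (\ref{eS}) respectively. These give
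\begin{equation}\label{T2}
\dot T=-2BN+2\rho\,(1-Q^2).
\end{equation}

Write $N(0)=2/(1+\kappa)$. Here $\kappa\ge0$, since $0<N(0)\le2$. At $y=0$, equation (\ref{eB}) reads $2Q=4-B$. Hence
$$B(0)=\frac{2(1+3\kappa)}{1+\kappa},\qquad T(0)=\frac4{1+\kappa}.$$
On $[0,y_1]$ we have $|Q|\le1$. So $H\le0$ there by (\ref{eH}), and $\dot Q\le Q^2-1$ by (\ref{eQ}). Let $r=e^{2y}$. Comparing with the solution of $\dot Q=Q^2-1$, and then integrating $\dot B=2QB$, we obtain
$$0\le N\le\frac2{1+\kappa r},\qquad B\le\frac{2(1+3\kappa)(1+\kappa)\,r}{(1+\kappa r)^2}.$$
It follows from (\ref{T2}) that $T\ge T_0$ on $[0,y_1]$, where
$$T_0(r)=\frac4{1+\kappa}-4(1+3\kappa)(1+\kappa)\int_1^r\frac{ds}{(1+\kappa s)^3}.$$
An elementary integration gives
$$\int_1^rT_0(s)\,ds=\frac{2(r-1)(3-r)}{1+\kappa r}.$$

Suppose that $r_1=e^{2y_1}<3$. Then this primitive is positive on $(1,r_1]$. The function $E$ is positive, and it decreases because $S<0$. Integration by parts therefore shows that $\int_1^{r_1}E\,T_0\,dr>0$. On the other hand, $\rho N$ vanishes at $0$ and at $y_1$, so (\ref{T1}) gives $\int_1^{r_1}E\,T\,dr=0$. This contradicts $T\ge T_0$.
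\end{proof}

\noindent
{\bf Proof of Proposition~\ref{lower}.} In each of the three cases below, $N$ is positive near the left end. It is therefore enough to exclude a first zero $y_1$.

\smallskip
(1) {\it The left end is a nut.} Then $N\to2$ and $E\dot w\to0$ at that end. By Lemma~\ref{wpos}, $\dot w\ge0$ everywhere. So (a) of Lemma~\ref{barrier} would hold.

\smallskip
(2) {\it The left end is a bolt and $S(0)\ge0$.} Let $K=2S+z+2$. By (\ref{eS}) and (\ref{ez}),
$$\dot K=(2-z)K+2\delta,\qquad K(0)=2S(0)\ge0 .$$
Hence $K\ge0$ everywhere. At any interior point where $z\le0$, we thus have $S\ge-1$ and $N=1+S+\frac12P>0$. So $\dot w(y_1)>0$. Since $E\dot w$ is non-decreasing, (a) would again hold.

\smallskip
(3) {\it The left end is a bolt and $S(0)<0$.} By Lemmas~\ref{negS} and~\ref{late},
$$w\le e^{-2/3}<\tfrac59\quad\text{on }[y_1,y_+).$$
The other conditions in (b) are provided by Lemma~\ref{negS}, so (b) would hold. \qed

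\medskip\noindent
{\bf Proof of Theorem~\ref{th1}.} By Lemma~\ref{upper} and Proposition~\ref{lower}, we have $-1<Q\le1$. Equation (\ref{eH}) then shows that $E\rho^2H$ is non-increasing. It vanishes at both ends, so it vanishes identically. Hence $H\equiv0$ and $Q\equiv1$, and $(g,J_+)$ is K\"ahler.

It remains to identify the metric, by the classical computation of \cite{Koiso,Cao,FIK}. We have $\dot B=2B$ and $P=pB$ for a constant $p>0$, so $f=\frac12pB+{\rm const}$. Equation (\ref{eB}) becomes
\begin{equation}\label{kahler}
\frac d{dB}\big(e^{-pB/2}B^2\rho\big)=\tfrac12\,e^{-pB/2}B\,(4-B).
\end{equation}
Let $(B_-,B_+)$ be the range of $B$. Recall that $n=1$. By (\ref{eB}), $B_-=2$ if the left end is a bolt, while $B_-=0$ if it is a nut. The right end is not a nut, as $Q=1$. We have $B_+=6$ if it is a bolt, and $B_+=\infty$ if it is infinite, because $f$ is proper.

In all cases $e^{-pB/2}B^2\rho$ vanishes at both ends, so that
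$$\int_{B_-}^{B_+}e^{p(4-B)/2}B\,(4-B)\,dB=0 .$$
The integral is strictly increasing in $p$. So $p$, and by (\ref{kahler}) the metric, is determined by $(B_-,B_+)$.

For $(0,6)$ we find $p=0$, and for $(0,\infty)$ we find $p=1$ and the flat metric. The Convention excludes both. For $(2,6)$ we obtain the Koiso--Cao soliton. For $(2,\infty)$ we obtain $p=\sqrt2$ and the Feldman--Ilmanen--Knopf soliton. These local identifications are global, since complete simply connected analytic manifolds which are locally isometric are isometric. \qed

\begin{rem}
(i) Compact Ricci solitons are Einstein or gradient shrinking. Theorem~\ref{th1} therefore shows that a non-Einstein compact four-dimensional Ricci soliton with an isometry group of dimension at least four is covered by the Koiso--Cao soliton. This contains Buttsworth's conjecture \cite{Bu}, for which only Lemmas~\ref{monotone} and~\ref{eps} are needed, besides (C).

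(ii) H.-D.~Cao has conjectured that compact non-Einstein Hermitian shrinking solitons of real dimension four are K\"ahler, see \cite{Xie}. Theorem~\ref{th1} confirms this when the isometry group has dimension at least four. The conclusion has to be read as K\"ahler for {\it some} complex structure, since the Koiso--Cao metric is also Hermitian, and not K\"ahler, with respect to $J_-$.
\end{rem}

\section{Three-dimensional groups and Type I singularities}

For actions of cohomogeneity one, the hypothesis on the dimension of the group can often be removed.

\begin{theo}\label{th2}
Let a compact connected Lie group $G$ act isometrically, with three-dimensional principal orbits, on a complete four-dimensional gradient shrinking Ricci soliton $M$. Assume that $M$ is non-compact, or that $G$ has a fixed point. Then the universal cover of $M$ is one of the solitons of Theorem~\ref{th1}.
\end{theo}

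\begin{proof}
Since $\pi_1(M)$ is finite, we may pass to covers and assume that $M$ is simply connected. We may also assume that $M$ does not split off a line and, by Theorem~\ref{th1}, that $G$ is three-dimensional and acts almost effectively. If $G$ were a torus, each of the at most two singular orbits would kill only one circle, and $\pi_1(M)$ would be infinite. So we take $G={\rm SU}(2)$.

Write $g=dt^2+\sum h_{ij}(t)\,\sigma_i\sigma_j$, with $h(t_0)$ diagonal. The mixed components of (\ref{soliton}) give $(h_{ii}-h_{jj})\,h'_{ij}=0$ at $t_0$. So we can rotate the coframe to make $h(t_0)$ and $h'(t_0)$ both diagonal. The tangential components of (\ref{soliton}) form a second-order ODE for $h$, which is invariant under changing the signs of two of the $\sigma_i$. By uniqueness, $h$ stays diagonal, and $g$ has the form (\ref{triaxial}).

If $M$ is non-compact, then $f$ is proper and monotone by Lemma~\ref{monotone}. Hence there is exactly one singular orbit, which we place at the left end. Under either hypothesis, then, at most one singular orbit is a surface. If there is one, we number the $a_i$ so that $a_1$ vanishes on it. Then $a_2=a_3>0$ there, by invariance under the isotropy circle. At a fixed point, all ratios $a_i/a_j$ tend to $1$. Thus the function
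$$\Phi=\log\frac{\max(a_1,a_2,a_3)}{\min(a_2,a_3)}\ge0$$
tends to zero at each singular orbit.

The variable $s=\int dt/\mu$ ranges over all of $\R$. By (\ref{ode}) and (\ref{triaxial}),
$$\frac{d^2}{ds^2}\log\frac{a_i}{a_j}=\mu^2(R_i-R_j)=4e^{-2f}(a_i^2-a_j^2)(a_i^2+a_j^2-a_k^2).$$
This is non-negative at any point where $a_i$ is the largest of the three coefficients. So at every point, $\Phi$ is touched from below by a smooth function whose second $s$-derivative is non-negative at that point. Hence $\Phi$ is convex in $s$.

At an infinite end, Lemma~\ref{growth} gives $\Phi=O(\sqrt t)=o(s)$. A convex function on $\R$ which tends to zero at $-\infty$ and is $o(s)$ at $+\infty$ vanishes identically. Therefore $a_2=a_3$, and the local vector field dual to $\sigma_1$ is an additional Killing field. It extends to $M$, which is analytic and simply connected \cite{No}. Theorem~\ref{th1} now applies.
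\end{proof}

Let $g(t)$, $0\le t<T$, be a Ricci flow on a closed manifold, with curvature bounded by $C/(T-t)$. By \cite{EMT}, the parabolic rescalings of $g(t)$ about any point at time $T$ subconverge smoothly to a gradient shrinking soliton. We call such a limit a {\it Type I model}.

\begin{cor}
If the manifold has dimension four and the isometry group of $g(0)$ has dimension at least four, then every Type I model is covered by one of the solitons of Theorem~\ref{th1}.
\end{cor}

\begin{proof}
The Killing fields of $g(0)$ remain Killing along the flow. For each rescaled metric, choose four of them whose 1-jets at the base point are orthonormal. A Killing field is determined from its 1-jet by a linear ODE whose coefficients are curvature components. So these fields subconverge to four independent Killing fields of the limit.
\end{proof}

\begin{rem}
Theorem~\ref{th1} fails for two-dimensional groups, as the toric soliton of \cite{BCCD} shows. Two cases with a three-dimensional group are not covered here. The first is that of compact solitons of cohomogeneity one under ${\rm SU}(2)$ whose two singular orbits are surfaces; the proof of Theorem~\ref{th2} applies to these only when the same coefficient $a_i$ vanishes at both ends. The second is that of ${\rm SO}(3)$-actions with two-dimensional orbits. We also make no claim about Cao's conjecture in the absence of symmetry.
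\end{rem}

\end{document}
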